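\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{example}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\CR}{\CC^{\times}_R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\sH}{\mathscr H}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fU}{\mathfrak U}
\newcommand{\bk}{\mathbf k}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
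\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Phase independence of GLSM invariants]{Phase independence of general GLSM invariants in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two orbifold phases of a compact Calabi--Yau gauged linear sigma model have equivalent quasimap cohomological field theories. The result holds in all genera, in broad and narrow sectors, and for every reductive gauge group. More precisely, in a frame supplied by the quantum Kirwan map, the invariants are rational functions of the K\"ahler parameters which do not depend on the phase. The proof has two main ingredients. First, a master space enlarged by a flag variety realizes the phases as Galois conjugate summands of a single theory. Second, a filtration which is compatible with this conjugation removes the auxiliary fields.
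\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A gauged linear sigma model (GLSM) is built from a representation $V$ of a reductive group $G$, an invariant polynomial $w$, an R-charge, and a character $\theta$ of $G$. The character selects a quotient $X_\theta=[V^{ss}(\theta)/G]$, called a \emph{phase}. Two phases of one model can look very different. A quintic threefold and the singularity of its equation arise in this way. For non-abelian $G$, so do pairs of Calabi--Yau threefolds which are not birational (see Example~\ref{ex}).

Witten \cite{Wi} predicted that the curve-counting theories of the phases of a Calabi--Yau model are nevertheless analytic continuations of one another. This is a principal motivation for the construction of GLSM invariants by Fan--Jarvis--Ruan \cite{FJR} and Favero--Kim \cite{FK}. We prove the prediction for quasimap invariants.

Each phase has a graded state space $H_\theta$ with a pairing $\eta$, and a cohomological field theory (CohFT)
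\[
\Omega^\theta_{g,n}=\sum_d q^d\,\Omega^\theta_{g,n,d},\qquad \Omega^\theta_{g,n,d}:H_\theta^{\ot n}\to H^*(\overline M_{g,n})\quad(\text{see }\S\ref{sec:inv}).
\]
These series are expanded in a direction which depends on $\theta$. To compare them we use the equivariant state space $\sH$ of $(V,w)$, which does not involve $\theta$, and the quantum Kirwan map $\kappa_\theta$. It sends an element of $\sH$ to a $q$-series with coefficients in $H_\theta[z]$ (see \S\ref{sec:caps}). When $\kappa_\theta(\alpha_1),\dots,\kappa_\theta(\alpha_m)$ is a basis, Givental's action rewrites $\Omega^\theta$ in this basis. We call the resulting CohFT $\Omega^{\theta,\alpha}$ (see \S\ref{sec:frames}).

\begin{Thm}\label{thm:main}
Consider a compact Calabi--Yau GLSM and two generic characters $\theta_\pm$ (Definition~\ref{def:glsm}). Let $\alpha_1,\dots,\alpha_m\in\sH$ be homogeneous elements which restrict to a basis of $H_{\theta_+}$. Then the $\kappa_\theta(\alpha_a)$ form a basis for both $\theta=\theta_+$ and $\theta=\theta_-$. The coefficients of
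\begin{enumerate}
\item the pairings $\eta\big(\kappa_\theta(\alpha)(-z),\kappa_\theta(\beta)(z)\big)$, for $\alpha,\beta\in\sH$, and
\item the classes $\Omega^{\theta,\alpha}_{g,n}$, for $2g-2+n>0$,
\end{enumerate}
are expansions of rational functions of $q$, and these functions are the same for $\theta_+$ and $\theta_-$. The poles in {\rm(2)} lie on a hypersurface independent of $g$ and $n$.
\end{Thm}

Fractional powers of $q$ are allowed here. Elements $\alpha_a$ as in the theorem always exist (Lemma~\ref{lem:kirwan}).

The theorem implies the correspondence in its usual analytic form. Write $q^d=e^{\lan\tau,d\ran}$, and let $\bS_\theta=S_\theta(z)e^{\tau/z}$ be the fundamental solution of the quantum connection (see \S\ref{sec:S}).

\begin{Thm}\label{thm:analytic}
For each phase of a compact Calabi--Yau GLSM, the series $S_\theta$ and $\Omega^\theta_{g,n}$ converge on a nonempty open set independent of $g$ and $n$. The coefficients of all the $\Omega^\theta_{g,n}$ lie in one finitely generated ring. They continue meromorphically along every path avoiding a certain hypersurface, algebraic in $q$.

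For each such path from the domain of $\theta_+$ to that of $\theta_-$, there is a constant, degree-preserving, symplectic isomorphism $\mathbb U:H_{\theta_+}[z^{\pm1}]\to H_{\theta_-}[z^{\pm1}]$ such that $R=\bS_{\theta_-}\mathbb U\,\bS_{\theta_+}^{-1}$ is polynomial in $z$ and
\[
\Omega^{\theta_+}=R^*\Omega^{\theta_-}.
\]
Here $R^*$ is Givental's action. The map $\mathbb U$ is the one which matches the $I$-functions $\bS_{\theta_\pm}^{-1}\kappa_{\theta_\pm}(\alpha)$.
\end{Thm}

Theorem~\ref{thm:main} has content even for a single phase. It writes $\Omega^\theta$ as a sum over stable graphs whose vertices are rational functions and whose edges come from genus zero. This is the shape of the Feynman rule of \cite{BCOV}.

In genus zero, phase transitions were established for the quintic by Chiodo--Ruan \cite{CR}, for further abelian models by Clader--Ross \cite{ClR} and Coates--Iritani--Jiang \cite{CIJ}, and for Grassmann flops by Priddis--Shoemaker--Wen \cite{PSW}, among others. Gonz\'alez--Woodward \cite{GW} gave a genus zero wall-crossing formula for GIT quotients without potential. In higher genus, semisimple theories can be compared using Teleman's classification \cite{Te}, as in \cite{IMRS}. This method does not apply to compact Calabi--Yau threefolds.

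Two recent papers treat the quintic in all genera. Guo--Janda--Ruan \cite{GJR} use the logarithmic GLSM. Chang--Chao--Fan \cite{CCF}, who also state the result for weighted Fermat hypersurfaces and their diagonal quotients, use the mixed-spin-P master space of \cite{CLLL,CGL}. Their paper is the closest to ours. It exchanges the two phases by exchanging the roots of a quadratic equation, and then keeps the degree-preserving part of the resulting transformation. Both ideas appear below in a different form.

A general model presents two further difficulties. First, when $G$ is non-abelian, Thaddeus' master space \cite{Th} usually has strictly semistable points, so it carries no quasimap theory. We remove these points by adding a flag variety, a device due to Mochizuki \cite{Mo}. The phases are then replaced by twisted flag bundles over them.

Second, there are no explicit periods with which to continue the theory or to remove the flags and the twisting. We replace analytic continuation by a field automorphism, and periods by the quantum Kirwan map of the master space. This map is algebraic and is compatible with localization. It therefore carries the Leray filtration of one flag bundle to that of the other. The associated graded theories are sums of copies of the original phases.

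We should be precise about the invariants. We use $0+$-stability and the Betti state space of \cite{FJR}. Our virtual class is a localized Euler class of the Koszul data constructed in \cite{FK}; for narrow insertions it is the cosection localized class. We do not compare it with the Todd--Chern class in twisted Hodge cohomology which \cite{FK} attaches to the same data. We also do not treat other values of the quasimap stability parameter, or phases with strictly semistable points.

\subsection{Structure of the paper}
In \S\ref{sec:glsm} we define the invariants and collect their formal properties. In \S\ref{sec:master} we construct the master space and the field automorphism. In \S\ref{sec:loc} we express the master theory through its fixed loci, and in \S\ref{sec:ends} we analyze the two fixed loci of interest. The theorems are proven in \S\ref{sec:proof}. The construction of the virtual class is deferred to Appendix~\ref{app}.

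\subsection{Notation and conventions}
We work over $\CC$, and (co)homology has complex coefficients. A class in $H^j$ has degree $j/2$, and $\deg z=1$. The Koszul sign rule is understood. Cotangent classes are those of coarse curves. We write $[f]_+$ for the part of $f$ with nonnegative powers of $z$.

\section{Gauged linear sigma models and their invariants}\label{sec:glsm}

\subsection{Input data}
We use the data of \cite[\S2.1]{FK}, without fixing a stability character. Thus $\Gamma\subseteq GL(V)$ is reductive, $\chi$ is a surjective character of $\Gamma$ with kernel $G$, and $w$ is a polynomial on $V$ of weight $\chi$. A central subgroup $\CR\subseteq\Gamma$ generates $\Gamma$ together with $G$, and $\chi$ has weight $d_w>0$ on it. We assume throughout that the weights $c_i$ of $\CR$ on $V$ are nonnegative. Put
\[
c_R=\sum c_i/d_w,\qquad \hat c=\dim V-\dim G-2c_R.
\]
Let $\widehat G$ be the space of rational characters of $G$, identified with that of $\Gamma/\CR$. Degrees lie in $\DD=\Hom(\widehat G,\QQ)$.

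\begin{Def}\label{def:glsm}
The GLSM is \emph{Calabi--Yau} if $\det V=0$ in $\widehat G$. It is \emph{compact} if the affine quotient of $\Crit(w)\subseteq V$ by $G$ is finite. A character $\theta$ is \emph{generic} if $V^{ss}(\theta)=V^s(\theta)\neq\emptyset$.
\end{Def}

The generic real characters with a given semistable locus form an open set, its \emph{chamber}. In a compact model the critical locus of every phase is proper, since its coarse space is projective over the affine quotient of $\Crit(w)$.

\begin{example}\label{ex}
Kapustka--Rampazzo \cite{KR} study a model with $G=GL_3$ and $V=\Hom(\CC^3,\CC^5)\oplus\CC^3$. The weights are $e_i$, five times each, and $e_i-2(e_1+e_2+e_3)$. The potential is linear in the second summand, which has R-charge one. Both characters $\pm(e_1+e_2+e_3)$ are generic. For general $w$, the two critical loci are non-birational Calabi--Yau threefolds.

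This model is compact. If the first component of a vector has rank at most two, a conjugate of the cocharacter $(1,1,-5)$ contracts the vector to $0$. If it has rank three and the vector is critical, the second component vanishes by smoothness, and the scalars contract the vector to $0$.

A similar argument applies to the usual model of a smooth Calabi--Yau complete intersection in a projective space or a Grassmannian.
\end{example}

\subsection{Landau--Ginzburg quasimaps}\label{sec:qmaps}
In the rest of \S\ref{sec:glsm} the model is compact but need not be Calabi--Yau, and $X=X_\theta$.

Let $\cC\to B$ be a family of prestable marked curves over a smooth base. A \emph{quasimap over $\cC$} is an LG quasimap to $X$ \cite[Definition 4.2.2]{FJR} whose coarse curve is obtained from a fiber of $\cC$ by inserting chains of rational \emph{bridges} at nodes and markings. Each bridge must have nonzero degree. We denote the $\Gamma$-bundle by $P$, and the line bundle associated with $\rho\in\widehat G$ by $L_\rho$.

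We also allow a marking to be \emph{free of type $h$}, where $h\in G$ has finite order. Such a marking contributes to $\omega^{\log}$ and has monodromy $h$. No chain is inserted there, and it may be a base point. The other markings are called \emph{ordinary}.

Let $Q$ be the stack of quasimaps over $\cC$ of degree $d$. Let $Z\subseteq Q$ be the locus where the section lies in $\Crit(w)$, and let $\fB$ be the smooth stack of underlying curves with bundles. We use the same letters for two-pointed chains of bridges of degree $d\ne0$.

The stack $Q$ is Deligne--Mumford and of finite type over $B$, and $Z$ is proper over $B$. For the universal curve over $\overline M_{g,n}$ and for chains, this is the $0+$ case of \cite[Theorem 1.1.1]{FJR}, which requires no good lift of $\theta$. The argument applies to any $\cC$, as for parametrized quasimaps in \cite{CKM,CCK}. Indeed, $\omega^{\log}$ is pulled back from $\cC$, so these are ordinary quasimaps to a locally trivial fibration, and components of $\cC$ are never contracted. At a free marking, bundles and sections extend over the special fiber by Hartogs' theorem on a cyclic cover.

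Suppose that $V^{ss}(\theta)\subseteq V^{ss}(\rho)$. On each component of a quasimap, one of finitely many $\CR$-homogeneous semi-invariants gives a nonzero section of some $L_\rho^k\ot(\omega^{\log})^l$ with $k>0$. Hence
\begin{equation}\label{eq:bound}
\lan\rho,d\ran\ \text{ is bounded below, for fixed $\cC$ and $\rho$.}
\end{equation}
The bound is $0$ if $\omega^{\log}$ is trivial. In that case quasimaps of degree zero are constant.

Let $\Lambda_\theta$ be the ring of series $\sum a_dq^d$, with exponents of bounded denominator, which have finitely many terms with $\lan\theta',d\ran$ below any bound, for each $\theta'$ in the chamber of $\theta$. By \eqref{eq:bound}, all our generating series have coefficients in $\Lambda_\theta$. Its fraction field contains the rational functions of $q$. This gives the meaning of ``expansion'' in Theorem~\ref{thm:main}, and bases are taken over this field.

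\subsection{State spaces and invariants}\label{sec:inv}
The state space and the equivariant state space are
\[
H_\theta=H^*(IX,\{\re w>0\}),\qquad
\sH=\bigoplus_{(h)}H^*_{\mathrm C(h)}(V^h,\{\re w>0\}).
\]
The sum runs over conjugacy classes of finite order, and $\mathrm C(h)$ is the centralizer. A class in $H^j$ of the sector $h$ is called homogeneous of degree $j/2+\age(h)-c_R$, where the age is that of $V-\mathfrak g$.

Since $c_i\ge0$, the R-charge contracts the affine quotient of $V$. So $H_\theta$ is the cohomology of the sheaf of vanishing cycles, which has compact support. In particular it satisfies Thom--Sebastiani and carries the perfect intersection pairing $\eta$, which pairs degrees adding up to $\hat c$. The inverse $\eta^{-1}$ is the class of the twisted diagonal $(x,h)\mapsto((x,h),(\zeta x,h^{-1}))$, where $\zeta=e^{\pi i/d_w}\in\CR$.

Let $\gamma$ be a tensor product of elements of $H_\theta$ at the ordinary markings and elements of $\sH$ at the free ones. In Appendix~\ref{app} we construct a homology class $[Z]_\gamma$. Its pushforward to $B$, multiplied by $q^d$ and summed over $d$, is a series $\Omega_\cC(\gamma)$ with coefficients in $H^*(B)$. The universal curve over $\overline M_{g,n}$ gives $\Omega^\theta_{g,n}$. Chains give correlators $\lan a\psi^k,b\psi^l\ran_{0,2}$, summed over $d\neq0$.

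\begin{Prop}\label{prop:axioms}
The classes $[Z]_\gamma$ are symmetric in the markings and compatible with base change. They have the following properties.
\begin{enumerate}
\item The coefficient of $q^d$ in $\Omega_\cC(\gamma)$ has degree $\hat c(g-1)+\deg\gamma-\lan\det V,d\ran$. For chains, add $1$.
\item Pull $[Z]_\gamma$ back to the stack of coarse domain curves with a chosen node, and push it forward to the moduli space for the curve normalized at that node. The result is the class with insertion $\gamma\ot\eta^{-1}$.
\item The degree zero invariant of a fixed two-pointed $\PP^1$ is $\eta$.
\item Suppose $T=\CC^\times$ acts on $V$, commuting with $\Gamma$ and preserving $w$. Then the classes are $T$-equivariant and satisfy the virtual localization formula.
\item Suppose a second moduli space is obtained from $Q$ by inserting constant components and adding fields on which $w$ does not depend. Write it as $Q\times_\fB\cY$, and suppose $\cY\to\fB$ is proper. For $f\in H^*(\cY)$, its class capped with $f$ pushes forward to $f_\fB\cap[Z]_\gamma$, where $f_\fB\in H^*(\fB)$ is the pushforward of $f\cap[\cY]^{\mathrm{vir}}$.
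\end{enumerate}
\end{Prop}

We call (2) the \emph{splitting formula}. The smoothing parameter of a node of $\cC$ is the product of those in the chain above it. So $\Omega_\cC$ can be computed by normalizing a node of $\cC$ and inserting $\eta^{-1}$. In particular $\Omega^\theta$ is a CohFT.

We also need \emph{twisted} theories. Let $\mathcal N$ be a virtual representation of $\Gamma\times T$ with no $T$-fixed part. Cap the classes with $1/e_T(R\pi_*P(\mathcal N))$, and replace $\eta(a,b)$ by $\eta(a,b/e_T(\mathcal N^h))$ on the sector $h$. The splitting formula persists, by the normalization sequence.

\subsection{The quantum Kirwan map and the vacuum}\label{sec:caps}
Let $\CC^\times$ act on $\PP^1$ with cotangent weight $-z$ at $\infty$, and regard $\PP^1$ as a family over $B\CC^\times$. Put an ordinary marking at $\infty$. With a free marking at $0$ we call this family the \emph{cap}, and define $\kappa=\kappa_\theta$ by
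\[
\eta(\kappa(\alpha),b)=\Omega_{\mathrm{cap}}(\alpha\ot b)\in\Lambda_\theta[z].
\]
This is a quasimap version of Woodward's quantum Kirwan map \cite{Wo}, analogous to the capped vertex of \cite{Ok}. Without the marking at $0$, the same formula defines the \emph{vacuum}, which we denote by $\kappa(\one)$. In the Calabi--Yau case, $\kappa$ preserves degrees, with $\deg\one=0$.

\begin{Lemma}\label{lem:kirwan}
The constant term of $\kappa$ is the restriction $\sH\to H_\theta$, and this map is surjective.
\end{Lemma}

\begin{proof}
The first claim is Proposition~\ref{prop:axioms}(3). For the second we follow Kirwan \cite{Ki}. By Luna's criterion, $V^h\cap V^{ss}$ is the semistable locus for $\mathrm C(h)$, so we may take $h=1$.

Each unstable stratum \cite{Ho} is induced from a bundle of affine spaces over a locus $F$ fixed by a cocharacter $\lambda$. The projection to $F$ is the limit under $\lambda$, so it preserves $w$. The equivariant cohomology of the stratum relative to $\{\re w>0\}$ is therefore that of $F$ for the centralizer of $\lambda$. The weights of $\lambda$ on the normal bundle are nonzero, so its Euler class acts injectively. Hence the Thom--Gysin sequences of the pairs break into short exact sequences.
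\end{proof}

\begin{Lemma}\label{lem:vac}
Let $\pi:\overline M_{g,n+1}\to\overline M_{g,n}$ be the forgetful map. Then
\[
\Omega_{g,n+1}\big(\gamma\ot\kappa(\one)|_{z=\psi_{n+1}}\big)=\pi^*\Omega_{g,n}(\gamma),\qquad
\Omega_{0,3}(a\ot b\ot\kappa(\one)|_{z=0})=\eta(a,b).
\]
\end{Lemma}

\begin{proof}
Let $\cC$ be the universal curve over $\overline M_{g,n+1}$, with only its first $n$ sections marked. Quasimaps over $\cC$ form the universal curve over the space of $n$-pointed quasimaps. So $\Omega_\cC=\pi^*\Omega_{g,n}$ by Proposition~\ref{prop:axioms}(5).

Now degenerate $\cC$ to the normal cone of the last section. The special fiber is the $(n+1)$-pointed curve glued to a $\PP^1$-bundle with cotangent class $-\psi_{n+1}$ at the node. The splitting formula gives the first identity.

For the second, degenerate a fixed two-pointed $\PP^1$ in the same way. Its terms of nonzero degree vanish by (5), since $1$ pushes forward to zero along the universal chain. Its degree zero term is $\eta$.
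\end{proof}

\subsection{Two-point operators}\label{sec:S}
For $\rho\in\widehat G$ put $\partial_\rho q^d=\lan\rho,d\ran q^d$, and let $\rho$ act on state spaces through $c_1(L_\rho)$. Define $S=S_\theta$ and $A_\rho$ by
\[
\eta(S(z)a,b)=\eta(a,b)+\Big\lan\frac a{z-\psi},b\Big\ran_{0,2},\qquad
\eta(A_\rho a,b)=\eta(\rho a,b)+\partial_\rho\lan a,b\ran_{0,2}.
\]
A map $\phi(z)$ between spaces with pairings is \emph{unitary} if $\phi(-z)^*\phi(z)=1$.

\begin{Lemma}\label{lem:S}
The following hold, also in the equivariant and twisted theories.
\begin{enumerate}
\item $\eta(S(x)a,S(y)b)=\eta(a,b)+(x+y)\big\lan\frac a{x-\psi},\frac b{y-\psi}\big\ran_{0,2}$. In particular $S$ is unitary.
\item $(z\partial_\rho-A_\rho)\circ S=S\circ(z\partial_\rho-\rho)$.
\item At an ordinary marking of $\cC$, an insertion $f(\psi)$ may be replaced by $[Sf]_+(\bar\psi)$, where $\bar\psi$ is the cotangent class of $\cC$.
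\item $(A_\rho-z\partial_\rho)\kappa(\alpha)=\kappa(\rho\alpha)$ for $\alpha\in\sH$.
\end{enumerate}
\end{Lemma}

\begin{proof}
On the stack of chains, let $D_{d_1,d_2}$ be the boundary divisor with degree $d_j$ on the side of the marking $j$. Let $\rho_j$ be $c_1(L_\rho)$ at that marking. We have the standard relations \cite{LP}
\[
\psi_1+\psi_2=\sum D_{d_1,d_2},\qquad
\rho_2-\rho_1=\lan\rho,d\ran\psi_1-\sum\lan\rho,d_2\ran D_{d_1,d_2}.
\]
The splitting formula turns them into (1) and (2).

The class $\psi-\bar\psi$ is the sum of the divisors which split off a chain containing the marking. This gives (3) by induction on the power of $\psi$.

On the cap, take $\infty$ as the first marking. The last two relations combine to $\rho_2-\rho_1=-z\lan\rho,d\ran+\sum\lan\rho,d_1\ran D_{d_1,d_2}$, which gives (4).
\end{proof}

\subsection{Frames and Givental's action}\label{sec:frames}
Let $\Omega$ be a CohFT on $(H,\eta)$ over a field, and let $\phi:H'[[z]]\to H[[z]]$ be a unitary isomorphism from a space $(H',\eta')$. The CohFT $\phi^*\Omega$ on $H'$ is a sum over stable graphs, weighted by $1/|\mathrm{Aut}|$. It has $\Omega$ at the vertices, $\phi(\psi)$ on the legs, and on the edges the bivector
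\[
\mathsf E(\psi',\psi'')=\frac{\eta^{-1}-(\phi(\psi')\ot\phi(\psi''))\,\eta'^{-1}}{\psi'+\psi''}.
\]
This is Givental's action of $\phi^{-1}$, without translation \cite{Gi}. It satisfies $(\phi\phi')^*=\phi'^*\phi^*$ \cite[\S2]{PPZ}.

The action preserves vacua \cite[\S7]{Te}. We need only the following consequence of Lemma~\ref{lem:vac}:
\begin{equation}\label{eq:vac}
(\phi^*\Omega^\theta)_{g,1}\big((\phi^{-1}\kappa(\one))(\psi)\big)=\pi^*(\phi^*\Omega^\theta)_{g,0}.
\end{equation}
To check it, pull back the graph sum by $\pi$. The boundary corrections to the cotangent classes are matched by the graphs whose leg lies on a trivalent rational vertex, because
\[
\mathsf E(x,0)\cdot_\eta\mathsf E(0,y)=-\frac{\mathsf E(x,y)-\mathsf E(0,y)}x-\frac{\mathsf E(x,y)-\mathsf E(x,0)}y.
\]

A \emph{frame} is a basis $e=(e_a)$ of $H[[z]]$ by elements of pure parity. Its Gram matrix is $\mathsf P_{ab}(z)=\eta(e_a(-z),e_b(z))$. The matrix $\mathsf P(0)^{-1}\mathsf P(z)$ is self-adjoint for $\mathsf P(0)$, with $z\mapsto-z$. Hence
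\[
\phi_e=e\circ\big(\mathsf P(0)^{-1}\mathsf P(z)\big)^{-1/2}
\]
is unitary when its source has the pairing $\mathsf P(0)$. We put $\Omega^e=\phi_e^*\Omega$. For $\Omega=\Omega^\theta$ and $e_a=\kappa_\theta(\alpha_a)$, this is the CohFT $\Omega^{\theta,\alpha}$ of Theorem~\ref{thm:main}. In the Calabi--Yau case, $\phi_e^{\pm1}$ is polynomial in $z$ by homogeneity.

\section{Construction of a master space}\label{sec:master}

From now on the GLSM is compact and Calabi--Yau. Fix a finite set of conjugacy classes of $G$. It should contain the sectors of $X_{\theta_\pm}$ and of the finitely many elements of $\sH$ under consideration.

\subsection{The enlarged model}
Choose a faithful representation $E$ of $\Gamma/\CR$ with trivial determinant and dimension $N\geq2$. Fix $r\ge\max(2,\dim\widehat G)$. Let $\theta_0,\dots,\theta_r$ be characters of $\Gamma/\CR$ with sum zero, to be specified below. Put
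\begin{align*}
G_M&=G\times\CC^\times\times GL_1\times\dots\times GL_{N-1},\\
V_M&=V\oplus\bigoplus_{j=0}^r\CC_{\xi-\theta_j}\oplus\Hom(\CC^1,\CC^2)\oplus\dots\oplus\Hom(\CC^{N-1},E).
\end{align*}
Here $\xi$ is the standard character of the factor $\CC^\times$. Let $x_j$ be the coordinate on $\CC_{\xi-\theta_j}$, and let $\delta_a$ be the inverse determinant of $GL_a$. The potential is still $w$, and the new fields have R-charge zero. The determinant of $V_M$ is
\[
c=(r+1)\xi+2\sum_a\delta_a.
\]
The quotient of the new fields by the new factors of the group is $\PP^r\times\Fl$, where $\Fl$ is the variety of full flags in $E$.

\begin{Prop}\label{prop:master}
We can choose the $\theta_j$, trivial on the fixed conjugacy classes, with $\theta_0$ and $\theta_1$ in the chambers of $\theta_+$ and $\theta_-$, such that the following holds. Let $\vartheta=\theta^\flat+b\xi+\sum b_a\delta_a$ be a very general real character close to $c$.
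\begin{enumerate}
\item $\vartheta$ is generic, and $w$ has proper critical locus on $M=[V_M^{ss}(\vartheta)/G_M]$.
\item For $i=0,1$, the locus $F_i\subseteq M$ where $x_j=0$ for all $j\ne i$ is the flag bundle $[(V^{ss}(\theta_i)\times\Fl)/G]$. Moreover $\theta^\flat+b\theta_i$ lies in the chamber of $\theta_i$.
\item $V_M^{ss}(\vartheta)\subseteq V_M^{ss}(c+\rho)$ for all sufficiently small $\rho\in\widehat G\oplus\QQ\xi$.
\end{enumerate}
\end{Prop}

\begin{proof}
Fix a maximal torus of $G_M$. A vector $v$ is semistable for a character if and only if, for every $g\in G_M$, the character lies in the cone spanned by the weights of $gv$.

Let $\Sigma'$ run over the sets of weights of $V$ and of the $\Hom$ summands, and put $\Lambda=\mathrm{span}(\Sigma')\cap\widehat G$. This is a finite list of subspaces, independent of the $\theta_j$. Choose $\theta_0',\dots,\theta'_r\in\widehat G$ with sum zero, with $\theta_0',\theta_1'$ in the required chambers, and such that any $\dim(\widehat G/\Lambda)$ of them form a basis of each $\widehat G/\Lambda$. This is possible because any $r$ of them vary freely. Put $\theta_j=\ell\theta'_j$, with $\ell$ large and divisible.

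(3) Suppose $c$ is a combination of a set $\Sigma$ of weights with positive coefficients. We claim that the span of $\Sigma$ contains $\widehat G\oplus\QQ\xi$. Write $\Sigma=\Sigma'\cup\{\xi-\theta_j\}_{j\in I}$. Comparing coefficients of $\xi$, we find $I\neq\emptyset$ and
\[
\sum_{j\in I}a_j\theta_j\in\Big(\mathrm{span}(\Sigma')-2\sum\delta_a\Big)\cap\widehat G,\qquad a_j>0,\quad\sum a_j=r+1.
\]
The right side is one of finitely many translates of $\Lambda$, independent of $\ell$. For large $\ell$, the convex hull of $\{\theta'_j\}_{j\in I}$ must therefore meet $\Lambda$. By general position these vectors span $\widehat G/\Lambda$. Their affine hull there contains $0$, so their differences also span. Hence the span of $\Sigma$ contains $\widehat G$, and then $\xi$. This proves the claim.

Any cone of weights containing $\vartheta$ contains $c$, since there are finitely many such cones and they are closed. By the claim it also contains $c+\rho$.

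(1) Semistability for the new factors of $G_M$ means that $x\ne0$ and the maps $\CC^1\to\dots\to E$ are injective. We make the following observation.
\begin{itemize}
\item[$(\dagger)$] A cocharacter of $G_M$ which fixes such a chain of injections, and pairs to zero with $\xi$ and all $\delta_a$, is trivial.
\end{itemize}
Indeed, it has weight zero on each successive quotient of the flag. So it acts trivially on each $\CC^a$ and on $E$, and $G$ acts on $E$ with finite kernel.

If $\vartheta$ were not generic, some semistable vector would be fixed by a nontrivial subtorus from a finite list, on which $\vartheta$ vanishes. Since $\vartheta$ is very general, all characters of $G_M$ would vanish on it. This contradicts $(\dagger)$. The coarse critical locus is a GIT quotient of $\Crit(w)\times\PP^r\times\Fl$ by $G$, so it is projective.

(2) On this locus, the Hilbert--Mumford criterion for $(v,\text{flag})$ reads
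\[
\lan\theta^\flat+b\ell\theta_i',\lambda\ran+\mu(\text{flag},\lambda)\ge0
\]
for all cocharacters $\lambda$ of $G$ under which $v$ has a limit. Here $|\mu|\le C\|\lambda\|$ with $C$ independent of $\ell$. As $\theta'_i$ is generic, there is $c_0>0$ with the following property. If $v$ is semistable, then $\lan\theta_i',\lambda\ran\geq c_0\|\lambda\|$ for all such $\lambda$. If not, then $\lan\theta'_i,\lambda\ran\le-c_0\|\lambda\|$ for some such $\lambda\neq0$. Both claims follow for large $\ell$.
\end{proof}

Everything in \S\ref{sec:glsm} applies to $M$, since compactness was used only through properness of the critical locus.

\subsection{The torus action}\label{sec:torus}
Let $T=\CC^\times$ act on $x_j$ with weight $j$, and trivially on the other fields. We use the $T$-equivariant theory of $M$ and set the equivariant parameter $t$ equal to $1$. Its state space is denoted by $H_M$.

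The fixed locus $M^T$ is a finite disjoint union of stacks $F_\lambda$. They are indexed by conjugacy classes of rational cocharacters $\lambda$ of $G_M$. Here $F_\lambda$ is the quotient, by the centralizer of $\lambda$, of the semistable vectors fixed by the combined action of $T$ and $\lambda$. It is a phase of a smaller GLSM. We twist its theory by the moving part of $V_M-\mathfrak g_M$, and write $H_\lambda$, $\Omega^\lambda$, $\kappa_\lambda$, $A^\lambda_\rho$ for the result. By localization, restriction is an isometry $H_M\cong\bigoplus H_\lambda$.

A character $\rho$ of $G_M$ acts on $H_\lambda$ as $\lan\rho,\lambda\ran$ plus a nilpotent operator. The locus $F_i$ corresponds to the cocharacter $\lambda_i$ of the factor $\CC^\times$ with $\lan\xi,\lambda_i\ran=-i$. Apply $(\dagger)$ to $\lambda-\lambda_i$. It shows that we can fix a character $\rho_0$ of $G_M$ with
\begin{equation}\label{eq:sep}
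\lan\rho_0,\lambda\ran\ne\lan\rho_0,\lambda_i\ran\qquad\text{for } i=0,1\text{ and all }\lambda\ne\lambda_i.
\end{equation}

\subsection{Coefficient fields}
We write the Novikov monomials of $M$ as $q^dy_0^{d_0}y_1^{d_1}\cdots y_{N-1}^{d_{N-1}}$, where $d_0$ and $d_a$ are the degrees of $L_\xi$ and $L_{\delta_a}$. Pairing with $\vartheta$ is an injective valuation on monomials with rational exponents.

Let $\bL$ be the field of complex series with finitely many terms below any given valuation. Let $\bL_0\subseteq\bL$ consist of the series without $q$, and let $\bk\subseteq\bL_0$ consist of those without $q$ and $y_0$. These fields are complete, with residue field $\CC$ and divisible value group, so they are algebraically closed. Let $\bk'$ be the algebraic closure of $\bk(y_0)$ in $\bL_0$. Finally, let
\[
\bK=\mathrm{Frac}\,\bk'[\DD]\subseteq\bL
\]
be the field of rational functions of $q$ over $\bk'$.

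\begin{Lemma}\label{lem:poly}
The coefficients of $\Omega^M_{g,n}$, $A^M_\rho$, $\kappa_M(\alpha)$ and $\kappa_M(\one)$ are finite $\bk$-linear combinations of monomials $q^dy_0^{d_0}$.
\end{Lemma}

\begin{proof}
Take homogeneous equivariant insertions and restore $t$. The moduli spaces $Z$ are proper, so the term of degree $\mathbf d$ is polynomial in $t$. By Proposition~\ref{prop:axioms}(1), its cohomological degree is a constant minus $\lan c,\mathbf d\ran$. Hence $\lan c,\mathbf d\ran$ is bounded above.

By \eqref{eq:bound} and Proposition~\ref{prop:master}(3), $\lan c\pm\rho,\mathbf d\ran$ is bounded below for small $\rho\in\widehat G\oplus\QQ\xi$. So $(d,d_0)$ is bounded. Its denominators are bounded too.
\end{proof}

Put $p(\xi)=\prod_{j=0}^r(\xi+j)$. Let $\xi^{(i)}\in\bk'$ be the root of $p(\xi)=y_0$ with constant term $-i$.

\begin{Lemma}\label{lem:galois}
There is an automorphism $\varsigma$ of $\bK$ with $\varsigma(\xi^{(0)})=\xi^{(1)}$ which preserves $\bk'$ and fixes $\bk$, all $q^d$, and all $y_0^{d_0}$. It commutes with every $\partial_\rho$.
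\end{Lemma}

\begin{proof}
For each $k$, the polynomial $s^k-p(\xi)$ is irreducible in $\bk[s,\xi]$, by Eisenstein's criterion at $\xi$. So $p(\xi)-y_0$ is irreducible over the union of the fields $\bk(y_0^{1/k})$. This gives $\varsigma$ on $\bk'$, and we extend it by fixing the $q^d$. The last claim holds because derivations extend uniquely to algebraic extensions.
\end{proof}

Thus $\varsigma$ fixes all the invariants in Lemma~\ref{lem:poly}.

\section{Localization}\label{sec:loc}

The following is a quasimap version of Givental's localization argument \cite{Gi}; compare \cite{CGL}. There is no translation, because the curves have no rational tails.

\begin{Prop}\label{prop:R}
There is a unitary isomorphism $R:H_M\ot\bL[[z]]\to\bigoplus H_\lambda\ot\bL[[z]]$ such that
\begin{gather*}
\Omega^M=R^*\Big(\bigoplus\Omega^\lambda\Big),\qquad R\,\kappa_M=\bigoplus\kappa_\lambda,\\
R\circ(z\partial_\rho-A^M_\rho)=\Big(z\partial_\rho-\bigoplus A_\rho^\lambda\Big)\circ R.
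\end{gather*}
The second identity includes the vacuum.
\end{Prop}

\subsection{Setup for the proof}
Call a component of a $T$-fixed quasimap \emph{moving} if $T$ acts nontrivially on it. Only bridges can move.

On a connected union of non-moving components, a finite cover of $T$ acts by gauge transformations. It does so through a constant conjugacy class $\lambda$, which reduces the bundle to the centralizer of $\lambda$. So this part of the curve is a quasimap to $F_\lambda$. The moving part of its deformation theory gives the twisting of \S\ref{sec:torus}.

At a node between a moving and a non-moving component, $-\psi'-\psi''$ has nonzero weight and is invertible. Pulling back to the corresponding boundary divisor multiplies the contribution of the fixed locus by this class. By the splitting formula, we may therefore compute the contribution by cutting the node and inserting
\begin{equation}\label{eq:cut}
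\eta^{-1}/(-\psi'-\psi'').
\end{equation}

Let $\{u_a\}$ and $\{u^a\}$ be dual bases of $H_M$. For $b\in H_M$, consider
\[
b+\sum_a\Big\lan\frac{u_a}{-z-\psi},b\Big\ran^M_{0,2}u^a,\qquad
\mathcal V_M(x,y)=\sum_{a,a'}\Big\lan\frac{u_a}{-x-\psi},\frac{u_{a'}}{-y-\psi}\Big\ran_{0,2}^Mu^a\ot u^{a'}.
\]
In each degree these are rational functions, which we expand at the origin. The first is $S_M(z)^{-1}b$.

Let $\mathcal L_b(z)$ be the sum of $b$ and the contributions to the first expression from chains whose first bridge moves. Let $\mathcal E(x,y)$ be the contribution to $\mathcal V_M$ from chains whose first and last bridges move. Both are power series, since the relevant cotangent weights are nonzero.

\subsection{Proof of Proposition \ref{prop:R}}
We use the subscript $F$ for the direct sum of the fixed theories. Define $R=S_FS_M^{-1}$. It is unitary and intertwines the connections, by Lemma~\ref{lem:S}(1),(2).

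For a power series $f(z)$ we have
\begin{equation}\label{eq:T}
\mathcal Tf:=f(z)+\sum_a\Big\lan\frac{u_a}{-z-\psi},f(\psi)\Big\ran_{0,2}^Fu^a=S_F^{-1}[S_Ff]_+.
\end{equation}
Indeed, for $f=b/(y-z)$ we have $[S_Ff]_+=S_F(y)b/(y-z)$, and \eqref{eq:T} is Lemma~\ref{lem:S}(1).

Cut off the maximal non-moving ends of a chain, using \eqref{eq:cut}. This gives
\[
S_M^{-1}b=\mathcal T\mathcal L_b,\qquad\mathcal V_M=\mathcal V_F+(\mathcal T\ot\mathcal T)\mathcal E.
\]
The first identity says that
\begin{equation}\label{eq:leg}
Rb=[S_F\mathcal L_b]_+.
\end{equation}
In particular $R$ has no negative powers of $z$. By Lemma~\ref{lem:S}(1), in both theories
\[
(x+y)\mathcal V=\eta^{-1}-(S(x)^{-1}\ot S(y)^{-1})\eta^{-1}.
\]
So applying $S_F(x)\ot S_F(y)$ to the second identity gives
\begin{equation}\label{eq:edge}
\big[(S_F(x)\ot S_F(y))\,\mathcal E\big]_+=\frac{\eta^{-1}-(R(x)\ot R(y))\eta^{-1}}{x+y}.
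\end{equation}

Now localize $\Omega^M_{g,n}$. In each chain of bridges which has a moving bridge, cut out the part from the first moving bridge to the last. If the chain ends in a marking, extend this part to the marking. What remains is a collection of quasimaps to fixed loci, indexed by the vertices of a stable graph. By \eqref{eq:cut}, the legs carry $\mathcal L_b(\psi)$ and the edges carry $\mathcal E(\psi',\psi'')$. Lemma~\ref{lem:S}(3) converts these into \eqref{eq:leg} and \eqref{eq:edge}, evaluated at the classes $\bar\psi$. This is the graph sum $R^*\Omega^F$.

For the cap and the vacuum there is one vertex and one leg, with $\bar\psi=-z$. We obtain $\eta(\kappa_M(\alpha),b)=\eta(\kappa_F(\alpha),R(-z)b)$. By unitarity, $R\kappa_M=\kappa_F$. \qed

\section{The flag bundles}\label{sec:ends}

Fix $i\in\{0,1\}$, and write $X=X_{\theta_i}$ and $F=F_i$. In this section we compute the leading part of the twisted theory of $F$.

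A quasimap to $F$ adds to a quasimap to $X$ a line bundle $L_\xi$, a section $x_i$ of $L_\xi\ot L_{\theta_i}^{-1}$, and a chain of bundles mapping to $P(E)$. The twisting class is
\begin{equation}\label{eq:twist}
\prod_{j\ne i}e_T\big(R\pi_*(L_\xi\ot L_{\theta_j}^{-1})\big)^{-1},
\end{equation}
where the $j$th line bundle has equivariant Chern class $\xi-\theta_j+j$. At free markings we only use types $h\in G\subseteq G_M$, so the new bundles have no monodromy there.

Forget the new fields and contract the bridges which become constant. This identifies the moduli space for $F$ with $Q\times_\fB\cY$, where $Q$ and $\fB$ belong to $X$. The fiber of $\cY$ over $(C,P)$ is the space of quasimaps over $C$ for the new fields alone. In each degree, $\cY\to\fB$ is proper, as in \S\ref{sec:qmaps}.

\subsection{The theory of the fiber}
Let $f$ be a polynomial in $\xi$ and the $\delta_a$, inserted at a smooth point or a free marking. At an ordinary marking of type $h$ we may insert a class in $H^*(\Fl^h)$. Integrate these insertions and \eqref{eq:twist} over the fiber of $\cY$ at $(C,P)$, and sum over the new degrees. We denote the result by $Y_C\in\bL_0$.

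These are quasimap invariants without potential. They are deformation invariant and satisfy the splitting formula, for a nonzero multiple of the Poincar\'e pairing on $\Fl^h$. Let
\[
\Phi_h(f)\in H^*(\Fl^h)\ot\bL_0
\]
be the vector defined by the cap with the flat bundle of monodromy $h$, at $z=0$. By the splitting formula, inserting $\Phi_h(f)$ at an ordinary marking is the same as making the marking free and inserting $f$.

We use two facts about the small quantum cohomology $QH(\Fl)$ over $\bk$.
\begin{itemize}
\item It is generated by the $\delta_a$, and its trace is computed by integrals over hyperquot schemes of $\PP^1$ \cite{CF}.
\item It is semisimple, since its version over $\CC[y_1,\dots,y_{N-1}]$ is an integral domain \cite{Ko}.
\end{itemize}
Let $\varepsilon$ run over its primitive idempotents, and let $1/\Delta^{\Fl}_\varepsilon\in\bk$ be the trace of $\varepsilon$. Regard $\cA=QH(\Fl)\ot_\bk\bL_0$ as a quotient of $\bL_0[\xi,\delta]$ by sending $\xi$ to $\xi^{(i)}$. Write $f(\varepsilon)$ for the eigenvalue of $f$ on $\varepsilon$. Put
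\[
\Delta_{i,\varepsilon}=p'(\xi^{(i)})\,\Delta_\varepsilon^{\Fl},\qquad
\nu_i^d=\prod_{j=0}^r(\xi^{(i)}+j)^{\lan\theta_j,d\ran}.
\]
The exponents are integers for the degrees which occur, since the $L_{\theta_j}$ have no monodromy.

\begin{Lemma}\label{lem:fiber}
Each $\Phi_h$ induces an isomorphism $\cA\cong H^*(\Fl^h)\ot\bL_0$. There is a unit $s\in QH(\Fl)$, independent of $i$, with the following property. Let $C$ be smooth of genus $g$, let $P$ have degree $d$, and let all markings be free, of types $h_1,\dots,h_n$. Then
\[
Y_C(f)=\nu_i^d\sum_\varepsilon f(\varepsilon)\,\Delta_{i,\varepsilon}^{\,g-1}\,s(\varepsilon)^{-\sum\age_E(h_k)}.
\]
\end{Lemma}

\begin{proof}
Push $P(E)$ and the $L_{\theta_j}$ forward to the coarse curve. This removes the free markings. It gives a bundle of degree $e=-\sum\age_E(h_k)$ and line bundles of degrees $m_j=\lan\theta_j,d\ran$. So it suffices to treat an unmarked curve with arbitrary bundles. By deformation invariance, $Y_C$ depends only on $(g,e,m)$.

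In genus zero, the moduli space is the product of a projective space and a hyperquot scheme. By Lagrange inversion, the first factor contributes
\begin{equation}\label{eq:lagrange}
\sum_ky_0^k\operatorname*{Res}_{\xi=-i}\frac{f(\xi)\prod_j(\xi+j)^{m_j}}{p(\xi)^{k+1}}\,d\xi
=\frac{f(\xi^{(i)})\prod_j(\xi^{(i)}+j)^{m_j}}{p'(\xi^{(i)})}.
\end{equation}
Thus for $(g,e,m)=0$, the functional $Y_C$ is the trace on $\cA$ with $\mathrm{tr}\,\varepsilon=1/\Delta_{i,\varepsilon}$. By splitting, $\mathrm{tr}(ff')$ is the pairing of $\Phi_1(f)$ with $\Phi_1(f')$. The map $\Phi_1$ is surjective because its constant term is. So it identifies $\cA$ with $H^*(\Fl)\ot\bL_0$.

Splitting off a cap which carries the insertion shows that $Y_C(f)=\mathrm{tr}(f\,Y_{g,e,m})$ for some $Y_{g,e,m}\in\cA$. Splitting at a separating node shows that $Y_{g,e,m}$ is multiplicative in $(g,e,m)$. Splitting at a nonseparating node gives $Y_{1,0,0}=\sum\Delta_{i,\varepsilon}\varepsilon$. By \eqref{eq:lagrange}, $Y_{0,0,m}=\prod_j(\xi^{(i)}+j)^{m_j}$. The element $s=Y_{0,1,0}$ has inverse $Y_{0,-1,0}$, and is determined by the hyperquot factor alone. This proves the formula.

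In particular, the pairing of $\Phi_h(f)$ with $\Phi_{h^{-1}}(f')$ is the trace of $ff'$ times a unit. This form has rank $N!=\dim H^*(\Fl^h)$. So both maps are surjective, and their kernels are the kernel of the projection to $\cA$.
\end{proof}

\subsection{Symbols}
The cohomology of each component of $\Fl^h$ is generated by the $\delta_a$, and $\mathrm C(h)$ preserves each component. Choose monomial bases. By Leray--Hirsch, the state space of $F$ becomes
\[
H_F=\bigoplus_{(h)}(H_{\theta_i})_h\ot H^*(\Fl^h).
\]
We grade it \emph{by the degree of the first factor only}. Scalars in $\bL$ have degree zero.

The pairing, the classes $\Omega_\cC$, and the vectors $\kappa(\alpha)$ of $X$ are homogeneous. Call the corresponding object for $F$ \emph{filtered} if it has no components of smaller degree than for $X$. Its \emph{symbol} is then its component of that degree. For a vector $\kappa_F(\alpha f)$, the reference degree is $\deg\alpha$.

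Filtered objects are closed under contraction, under inversion when the symbol is invertible, and under the square root in \S\ref{sec:frames}. These operations commute with taking symbols. Hence so does the passage from $(\Omega,e)$ to $\Omega^e$, provided the symbol of $e$ is a frame.

Choose polynomials $f_{h,\varepsilon}\in\bk[\delta]$ representing $s^{\age_E(h)}\varepsilon$. The exponents are integers because $\det E$ is trivial, and the choice does not involve $i$. For $\alpha\in\sH$ and $a\in H_{\theta_i}$ in the sector $h$, put
\[
\alpha^\varepsilon=\alpha f_{h,\varepsilon},\qquad a^\varepsilon=a\ot\Phi_h(f_{h,\varepsilon}).
\]
By Lemma~\ref{lem:fiber}, the maps $a\mapsto a^\varepsilon$ identify $\bigoplus_\varepsilon H_{\theta_i}\ot\bL$ with $H_F\ot\bL$.

Put $\tilde q_i^{\,d}=\nu_i^dq^d$. Its valuation is $\lan\theta^\flat+b\theta_i,d\ran$. By Proposition~\ref{prop:master}(2), the substitution $q\mapsto\tilde q_i$ converges in $\bL$ on the series of the phase $X$.

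\begin{Prop}\label{prop:symbol}
The pairing, the CohFT, the quantum Kirwan map and the vacuum of $F$ are filtered. Their symbols are given by
\begin{align*}
\sym\eta_F(a^\varepsilon,b^\varepsilon)&=\Delta_{i,\varepsilon}^{-1}\,\eta(a,b),\\
\sym\Omega^F_{g,n}(a_1^\varepsilon\ot\dots\ot a_n^\varepsilon)&=\Delta_{i,\varepsilon}^{\,g-1}\,\Omega^{\theta_i}_{g,n}(a_1\ot\dots\ot a_n)\qquad(n\geq1),\\
\sym\kappa_F(\alpha^\varepsilon f)&=f(\varepsilon)\,\kappa_{\theta_i}(\alpha)^\varepsilon,\\
\sym\kappa_F(\one)&=\sum_\varepsilon\kappa_{\theta_i}(\one)^\varepsilon,
\end{align*}
where the right sides are evaluated at $\tilde q_i$. The first two symbols vanish on inputs with different idempotents.
\end{Prop}

\begin{proof}
Each insertion is the product of a class from $X$ and a class from $\cY$. By Proposition~\ref{prop:axioms}(5), pushing forward to the moduli space for $X$ gives $f_\fB\cap[Z]_\gamma$. The components of $f_\fB$ of positive degree raise the degree of the result. Its component in $H^0(\fB)$ is $Y_C$, which we may evaluate on a smooth curve.

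Make all markings free. By Lemma~\ref{lem:fiber}, the factors $s^{\age_E(h)}$ cancel. We get $Y_C=f(\varepsilon)\Delta_{i,\varepsilon}^{\,g-1}\nu_i^d$ if all idempotents equal $\varepsilon$, and $Y_C=0$ otherwise. This computes the symbol of $\Omega^F_\cC$ for the universal curve, the cap, and the vacuum.

Integration along $\Fl^h$ shows that $\eta_F$ is filtered, with symbol the product of $\eta$ and the pairing of the fiber. The pairing of two vectors $\Phi$ is the case $g=0$, $d=0$ of the same computation. Raising an index gives the last two formulas.
\end{proof}

\begin{Lemma}\label{lem:eigen}
The eigenvalues of $A^F_\rho$ are the numbers $\rho(\varepsilon)$, where $\rho$ is evaluated by sending $\widehat G$ to $0$, $\xi$ to $\xi^{(i)}$, and $\delta_a$ to $\delta_a(\varepsilon)\in\bk$.
\end{Lemma}

\begin{proof}
Choose homogeneous $\beta_a\in\sH$ which restrict to a basis of $H_{\theta_i}$. The vectors $\kappa_F(\beta_a^\varepsilon)|_{z=0}$ form a basis, because their symbols do. By Lemma~\ref{lem:S}(4), $A^F_\rho$ sends them to $\kappa_F(\rho\beta_a^\varepsilon)|_{z=0}$. The $\widehat G$-part of $\rho$ raises the degree of $\beta_a$ by one. So by Proposition~\ref{prop:symbol}, the matrix of $A^F_\rho$ is triangular with the stated diagonal.
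\end{proof}

\section{The phase transition}\label{sec:proof}

\subsection{A lemma}
Let $\mathrm{pr}_i$ be the projection onto $H_{\lambda_i}$. Put $\Pi_i=R^{-1}\mathrm{pr}_iR$, with $R$ as in Proposition~\ref{prop:R}.

\begin{Lemma}\label{lem:proj}
The projectors $\Pi_0$ and $\Pi_1$ have entries in $\bK[[z]]$, and $\varsigma(\Pi_0)=\Pi_1$.
\end{Lemma}

\begin{proof}
Write $A=A^M_{\rho_0}$ and $\partial=\partial_{\rho_0}$. The map $R(0)$ conjugates $A$ to $\bigoplus A^\lambda_{\rho_0}$. The eigenvalues of $A_{\rho_0}^\lambda$ are congruent to $\lan\rho_0,\lambda\ran$ modulo positive valuation. So by \eqref{eq:sep}, the summand $\lambda_i$ shares no eigenvalue with the others. Hence $\Pi_i(0)$ is the spectral projector of $A$ for the set of eigenvalues in Lemma~\ref{lem:eigen}.

These two sets lie in $\bk'$, and $\varsigma$ carries the first to the second. The matrix $A$ has entries in $\bK$ and is fixed by $\varsigma$. This proves the lemma at $z=0$.

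Write $\Pi_i=\sum\Pi_{i,k}z^k$. It commutes with $z\partial-A$ and is idempotent, so
\[
[A,\Pi_{i,k}]=\partial\,\Pi_{i,k-1},\qquad\Pi_{i,k}=\sum_{l=0}^k\Pi_{i,l}\Pi_{i,k-l}.
\]
Decompose these equations into blocks with respect to $\Pi_{i,0}$. The first determines the off-diagonal blocks of $\Pi_{i,k}$, since the two spectra are disjoint. The second determines the diagonal blocks. This recursion is defined over $\bK$ and commutes with $\varsigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The theory of a phase depends only on its chamber, so we may replace $\theta_+,\theta_-$ by $\theta_0,\theta_1$.

\subsubsection{Conjugate frames}
Put $e^{(i)}_{a,\varepsilon}=\Pi_i\,\kappa_M(\alpha_a^\varepsilon)$. By Lemmas~\ref{lem:poly} and~\ref{lem:proj}, these vectors are defined over $\bK$, and $\varsigma e^{(0)}=e^{(1)}$. By Proposition~\ref{prop:R},
\[
Re_{a,\varepsilon}^{(i)}=\kappa_{F_i}(\alpha_a^\varepsilon).
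\]
For $i=0$ the symbols of these vectors form a frame, by Lemma~\ref{lem:kirwan} and Proposition~\ref{prop:symbol}. So $e^{(0)}$ is a frame of the image of $\Pi_0$. Applying $\varsigma$, we see that $e^{(1)}$ is a frame of the image of $\Pi_1$. Comparing ranks gives $\dim H_{\theta_1}=m$.

Choose a frame $e'$ of the image of $1-\Pi_0$ over $\bK[[z]]$. The Gram matrix of $(e^{(0)},e')$ is block diagonal, because $R$ is unitary. By Proposition~\ref{prop:R} and the composition law, $\Omega^M$ in this frame is the direct sum of $(\Omega^{F_0})^{Re^{(0)}}$ and a theory on the complement. The same holds for $F_1$ and the frame $(e^{(1)},\varsigma e')$.

Now $\Omega^M$ is defined over $\bK$ and fixed by $\varsigma$. For $n\ge1$ we can isolate the first summand by the choice of inputs. Hence its classes are defined over $\bK$, and
\begin{equation}\label{eq:conj}
\varsigma\,(\Omega^{F_0})^{Re^{(0)}}_{g,n}=(\Omega^{F_1})_{g,n}^{Re^{(1)}}\qquad(n\ge1).
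\end{equation}
For the same reason, the pairing of $\kappa_{F_0}(\alpha^\varepsilon)$ with $\kappa_{F_0}(\beta^\varepsilon)$ or with $\kappa_{F_0}(\one)$ lies in $\bK[[z]]$, and $\varsigma$ carries it to the corresponding pairing for $F_1$.

\subsubsection{Passing to symbols}
Give the index $(a,\varepsilon)$ the degree of $\alpha_a$. Taking the symbol of any of these quantities selects coefficients by degree, in the same way for $i=0$ and $i=1$. So it commutes with $\varsigma$.

The symbol of the Gram matrix of $e^{(0)}$ is invertible at $z=0$. Hence so is that of $e^{(1)}$. By Proposition~\ref{prop:symbol}, the $m$ vectors $\kappa_{\theta_1}(\alpha_a)|_{z=0}$ are independent. Thus the $\kappa_{\theta_1}(\alpha_a)$ form a frame.

We can now apply Proposition~\ref{prop:symbol} to both sides of \eqref{eq:conj}. In a graph sum, a vertex of genus $g_v$ contributes $\Delta_{i,\varepsilon}^{\,g_v-1}$ and an edge contributes $\Delta_{i,\varepsilon}$. So on inputs with one idempotent $\varepsilon$, the symbol of $(\Omega^{F_i})_{g,n}^{Re^{(i)}}$ is $\Delta_{i,\varepsilon}^{\,g-1}\,\Omega_{g,n}^{\theta_i,\alpha}(\tilde q_i)$.

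Let $f_i$ be a coefficient of $\Omega_{g,n}^{\theta_i,\alpha}$ with $n\ge1$, or of a pairing as in (1), where we also allow $\beta=\one$. Since $\varsigma\Delta_{0,\varepsilon}=\Delta_{1,\varepsilon}$, we have shown that
\begin{equation}\label{eq:key}
f_0(\tilde q_0)\in\bK,\qquad\varsigma\big(f_0(\tilde q_0)\big)=f_1(\tilde q_1).
\end{equation}

\subsubsection{Removing the auxiliary variables}
Extend $\nu_0$ to a homomorphism $\DD\to\bk'^\times$ by choosing roots. Then $\varsigma\nu_0$ extends $\nu_1$, so $\varsigma\tilde q_0=\tilde q_1$. Expand $f_i$ as a series in the direction $\theta^\flat+b\theta_i$.

By \eqref{eq:key}, $f_0(\tilde q_0)=\mathsf A(\tilde q_0)/\mathsf B(\tilde q_0)$ with $\mathsf A,\mathsf B\in\bk'[\DD]$. An element of $\bL$ decomposes uniquely into terms lying in the spaces $\bL_0\,q^d$. Comparing these terms gives $\mathsf Bf_0=\mathsf A$, coefficient by coefficient. In the same way $(\varsigma\mathsf B)f_1=\varsigma\mathsf A$. The coefficients of $f_1$ are complex numbers, so applying $\varsigma^{-1}$ gives $\mathsf Bf_1=\mathsf A$.

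Choose a $\CC$-linear map $\bk'\to\CC$ which is nonzero on some coefficient of $\mathsf B$, and apply it to both identities. We obtain $\mathsf A',\mathsf B'\in\CC[\DD]$ with $\mathsf B'\ne0$ and
\[
\mathsf B'f_0=\mathsf A'=\mathsf B'f_1.
\]
This proves (1), and (2) for $n\ge1$.

\subsubsection{Unmarked curves and poles}
The case $\beta=\one$ shows that the coordinates of the vacuum in the frame $\kappa_{\theta_i}(\alpha_a)$ are rational and independent of $i$. The map $\pi^*$ is injective. So \eqref{eq:vac} deduces the case $n=0$ from the case $n=1$.

All the degrees which occur lie in one lattice $\DD_0\subseteq\DD$. The only denominators introduced above come from a resultant in Lemma~\ref{lem:proj} and from finitely many Gram determinants at $z=0$, if we take $e'$ to consist of projections of constant vectors. So all the rational functions in (2) lie in $\bk'[\DD_0][1/\mathsf B_0]$ for a single $\mathsf B_0$. A reduced fraction over $\CC$ stays reduced over $\bk'$, and $\mathsf B_0$ has finitely many irreducible factors. Hence these functions lie in $\CC[\DD_0][1/\mathsf D]$ for a single nonzero $\mathsf D$. \qed

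\subsection{Proof of Theorem \ref{thm:analytic}}
Put $I_\theta(\alpha)=\bS_\theta^{-1}\kappa_\theta(\alpha)$. By Lemma~\ref{lem:S}(2),(4), we have $z\partial_\rho I_\theta(\alpha)=-I_\theta(\rho\alpha)$. Let $I_\theta$ be the matrix with columns $I_\theta(\alpha_a)$. Then
\begin{equation}\label{eq:ode}
z\partial_\rho I_\theta=-I_\theta C_\rho,
\end{equation}
where $C_\rho$ expresses the $\kappa_\theta(\rho\alpha_a)$ in the frame. By Theorem~\ref{thm:main}(1), $C_\rho$ is rational in $q$ and independent of the phase.

\subsubsection{Convergence}
Fix a phase, and choose the $\alpha_a$ to restrict to a basis in that phase. Choose $\theta$ in its chamber so that $\theta$ is integral on $\DD_0$ and $\mathsf D$ has a unique monomial of smallest $\theta$-degree. By homogeneity we may set $z=1$.

The matrix $J=S^{-1}\kappa$ has an invertible constant term. Its exponents satisfy $\|d\|\le\mathrm{const}\cdot\lan\theta,d\ran$, by \eqref{eq:bound} with bound zero. Substitute $q^d=u^dx^{\lan\theta,d\ran}$ with $u\in\Hom(\DD_0,\CC^\times)$. Then $J=\sum_{k\geq0}J_k(u)x^k$, where $J_k$ is a Laurent polynomial of degree $O(k)$, and
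\[
x\partial_xJ=\theta J-JC_\theta.
\]
For $u$ outside a proper closed subset, $C_\theta$ is a rational function of $x$. The equation shows that it is a power series, so it is holomorphic at $x=0$. Thus $J$ is a formal solution of a linear system with a simple pole, and therefore converges.

By Baire's theorem, $\|J_k(u)\|\le K^{k+1}$ for some $K$, uniformly on some polydisc. Cauchy's estimates and the degree bound give an exponential bound for the coefficients of $J_k$. So $J$ converges for $u$ near the unit torus and $x$ small.

The matrix $S^{-1}$ is the identity plus terms which raise the degree, while $\kappa$ does not raise the degree. So $J=S^{-1}\kappa$ is a block triangular factorization. Its factors are rational functions of $J$ whose denominators have nonzero constant term. Hence $S$, $\kappa$ and $\phi_e^{\pm1}$ converge on a smaller region of the same kind. So does the expansion of $1/\mathsf D$.

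Since $\Omega^\theta=(\phi_e^{-1})^*\Omega^{\theta,\alpha}$, all coefficients of $\Omega^\theta$ lie in the ring generated over $\CC[\DD_0][1/\mathsf D]$ by the finitely many coefficients of $\phi_e^{\pm1}$. This proves finite generation, and convergence on a common domain.

\subsubsection{Continuation}
Now use the same $\alpha_a$ in both phases. By Theorem~\ref{thm:main}(1), this changes the frames by rational matrices. By \eqref{eq:ode}, $I_{\theta_\pm}$ continue along any path which avoids the poles of the $C_\rho$. The factorization then continues $S$, $\kappa$ and $\Omega$ meromorphically.

Both $I_{\theta_+}$ and $I_{\theta_-}$ are fundamental solutions of \eqref{eq:ode}. So $\mathbb U=I_{\theta_-}I_{\theta_+}^{-1}$ is constant, and it preserves degrees. Since $\bS$ is unitary, the Gram matrix of $I_{\theta_\pm}$ is that of $\kappa_{\theta_\pm}$, which is independent of the phase. So $\mathbb U$ is unitary, that is, symplectic for Givental's form.

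Let $\phi_\pm$ be the unitary maps attached to the two frames. Their Gram matrices agree, so
\[
\phi_-\phi_+^{-1}=\kappa_{\theta_-}\kappa_{\theta_+}^{-1}=\bS_{\theta_-}\mathbb U\,\bS_{\theta_+}^{-1},
\]
and this is polynomial in $z$. Theorem~\ref{thm:main} says that $\phi_+^*\Omega^{\theta_+}=\phi_-^*\Omega^{\theta_-}$. Hence $\Omega^{\theta_+}=(\phi_-\phi_+^{-1})^*\Omega^{\theta_-}$. \qed

\appendix

\section{The virtual class}\label{app}

The construction below is a topological form of cosection localization. Related Gysin maps appear in work of Kiem--Li \cite{KL1,KL2}, Cao--Zhao \cite{CZ} and Cao--Toda--Zhao \cite{CTZ}. We include it to have the properties in Proposition~\ref{prop:axioms} in one place. Borel--Moore homology is defined by dualizing complexes, so no stack needs to be separated. Equivariant classes are defined by finite-dimensional approximation.

\subsection{A localized Gysin map}
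A \emph{Koszul datum} on a stack $\fU$ of finite type consists of
\begin{itemize}
\item a vector bundle $\mathcal B$ with a section $\beta$, whose zero locus is $Q$;
\item a function $W$ on $\fU$;
\item a section $\sigma$ of $\mathcal B^\vee|_Q$, whose zero set is $Z$.
\end{itemize}
We require that $\sigma$ extend locally to a section $\tilde\sigma$ of $\mathcal B^\vee$ with $\tilde\sigma(\beta)=W$.

Consider the space of pairs $(b,s)\in\mathrm{Tot}\,\mathcal B\times[0,\infty)$ with $\beta=sb$. The function $\tilde\sigma(b)$ is globally defined on it, since it equals $W/s$ for $s>0$ and $\sigma(b)$ for $s=0$. The closed subset $\{\re\tilde\sigma(b)\le0\}$ gives a boundary map
\[
H^{BM}_*(\{\re W\le0\})\to H^{BM}_*\big(\{\re\sigma\le0\}\subseteq\mathcal B|_Q\big).
\]
Over $Q\setminus Z$ the set on the right is a bundle of closed half-spaces, which has no Borel--Moore homology. So the target is $H_*^{BM}(\mathcal B|_Z)$. With the Thom isomorphism we obtain
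\[
\beta^!:H^{BM}_*(\{\re W\le0\})\to H^{BM}_{*-2\operatorname{rank}\mathcal B}(Z).
\]

\begin{Lemma}\label{lem:gysin}
The following hold.
\begin{enumerate}
\item The map $\beta^!$ commutes with proper pushforward, smooth pullback, and cap product with cohomology classes with supports. Hence it commutes with refined Gysin maps.
\item Let $\mathcal B'\subseteq\mathcal B$ be a subbundle such that $\sigma|_{\mathcal B'}$ also has zero set $Z$. Let $\beta''$ be the induced section of $\mathcal B''=\mathcal B/\mathcal B'$, and let $\beta'$ be the induced section of $\mathcal B'$ on the zero locus of $\beta''$. Then $\beta^!$ is the refined Gysin map of $\beta''$ followed by $\beta'^{\,!}$.
\item The map for a product of two Koszul data sends an exterior product to the exterior product of the images.
\end{enumerate}
\end{Lemma}

\begin{proof}
Each step of the construction has the properties in (1).

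For (2), degenerate $\mathcal B$ to $\mathcal B'\oplus\mathcal B''$ with a parameter $s_2$. In a local splitting, consider the space and the function
\[
\beta'=s_1b',\qquad\beta''=s_1s_2b'',\qquad\tilde\sigma'(b')+s_2\tilde\sigma''(b'')
\]
over the quadrant $s_1,s_2\ge0$. Specializing $s_2$ and then $s_1$ gives the composite. Specializing $s_1$ first gives $\beta^!$. After that, varying $s_2$ changes nothing, since the zero set of the cosection stays equal to $Z$. The two specializations to the corner agree.

For (3), use the product of the two spaces over the quadrant. Specializing along the diagonal gives the map for the product datum. Specializing one parameter at a time gives the exterior product.
\end{proof}

\subsection{Construction of the class}
Favero--Kim \cite[\S2.4]{FK} embed $Q$ as the zero locus of a section $\beta$ of a vector bundle on a Deligne--Mumford stack $\fU$. This stack is open in a vector bundle over $\fB$, and the evaluation maps extend to it.

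Let $W=\sum ev_k^*w$. In \cite[\S3.2]{FK} they construct, locally on $\fU$, sections $\tilde\sigma$ with $\tilde\sigma(\beta)=W$, up to their sign convention. These are unique up to contraction of a $2$-form with $\beta$, so their restrictions to $Q$ glue. The resulting $\sigma$ is the cosection induced by $dw$, and its zero set is $Z$; see \cite[\S3.6]{MF}. These constructions use only the universal curve and bundle. They do not use a good lift, stability of the curve, or semistability at a marking.

The class $ev^*\gamma$ is supported on $\{\re W\le0\}$. We define
\[
[Z]_\gamma=\Big(\prod r_k\Big)\,\beta^!\big(ev^*\gamma\cap[\fU]\big),
\]
where the $r_k$ are the orders of the isotropy groups at the markings, as in \cite{FK}.

By \cite[\S3.6]{FK}, any two choices are connected by open restrictions and by reductions along regular sections of quotient bundles. So the class is independent of choices, by Lemma~\ref{lem:gysin}(2).

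\begin{Rmk}
If all markings are narrow, then $W=0$. The boundary map then produces the normal cone, and the remaining steps intersect it with a section on which $\re\sigma>0$ away from $Z$. This is the cosection localized class of \cite{KL1}.
\end{Rmk}

\subsection{Proof of Proposition \ref{prop:axioms}}
Symmetry is clear, and base change follows from Lemma~\ref{lem:gysin}(1). Part (1) is the Riemann--Roch computation of \cite[Lemma 6.1.7]{FJR}.

(2) By \cite[\S\S3.7, 5.2, 5.3]{FK}, the datum over a boundary divisor is equivalent to the restriction of the datum for the normalized curve to the preimage of the twisted diagonal. The factors $r_k$ account for the multiplicities, as computed there. By Lemma~\ref{lem:gysin}(1), this restriction amounts to inserting the Thom class of the twisted diagonal. That class is supported where $w\boxplus w=0$, and its image in $H_\theta\ot H_\theta$ is $\eta^{-1}$. Lemma~\ref{lem:gysin}(3) handles disconnected curves.

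(3) After reduction, the datum is locally the diagonal of a sector of $X$, with $W$ the difference of the two copies of $w$ and with $\sigma=dw$. The gradient of $\re w$ is a section of the tangent bundle which avoids $\{\re\sigma\le0\}$ away from the critical locus. So $\beta^!$ intersects a cycle in $\{\re w\leq0\}$ with a cycle in $\{\re w\ge0\}$, after pushing them apart along this gradient. This is the intersection pairing.

(4) Choose the datum equivariantly. After inverting $t$, the class $[\fU]$ is the pushforward of $[\fU^T]/e_T(N_{\fU^T/\fU})$ \cite{AKLPR}. Cap with $ev^*\gamma$ and apply Lemma~\ref{lem:gysin}(1). Over $\fU^T$, the section $\beta$ lies in the fixed part of $\mathcal B$, and $\sigma$ vanishes on the moving part. By Lemma~\ref{lem:gysin}(2), we obtain the class of the fixed datum times $e_T(\mathcal B^{\mathrm{mov}})/e_T(N_{\fU^T/\fU})$. This factor is the inverse Euler class of the virtual normal bundle.

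(5) Contracting constant components does not change $R\pi_*P(V)$, and it is an open condition that $P$ descends. So we may pull back the resolution for $V$, and resolve the new fields separately. The bundle of the new datum is then a direct sum, with $W$ and $\sigma$ pulled back from the first summand. By Lemma~\ref{lem:gysin}(2), its class is $\beta^!$ applied to $ev^*\gamma$ capped with the smooth pullback of $[\cY]^{\mathrm{vir}}$ to $\fU\times_\fB\cY$. Push forward to $\fU$ using Lemma~\ref{lem:gysin}(1). \qed

\end{document}
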